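\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\setenumerate{label={\normalfont (\roman*)},itemsep=0pt}

\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\odd}{odd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainresult}{Theorem}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}

\begin{document}

\title[A duality theorem for Euler tours and odd cuts]{A duality theorem for Euler tours and odd cuts:\\ proof of the Eulerianity conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Euler's theorem extends from finite graphs to locally finite graphs compactified by their ends.
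We show that it extends to every Peano continuum: such a space has an Euler tour if and only if it has no odd cut.
This is the Eulerianity conjecture of Gartside and Pitz.

As consequences, we obtain Euler's theorem for all locally connected metrisable compactifications of locally finite graphs, whatever the dimension of their boundary, and we solve the problem of Treybig and Ward from 1981 to characterise the strongly irreducible images of the unit interval.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Euler's theorem is a duality theorem.
For finite connected graphs, having an Euler tour and having an odd cut are \emph{complementary}: every such graph has exactly one of the two properties.
In this paper we prove the same duality for every metric space that can be traced by a closed curve at all.

An infinite graph has to be compactified before a closed curve can trace it, and the usual points to add are its ends.
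Bürger and Kurkofka~\cite{BK} determined when these suffice for a given vertex set $U$ of a connected graph~$G$.
Either $G$ contains an undominating star attached to $U$, or $U$ lies in a subgraph that is compactified by its ends.
Such subgraphs are called \emph{tough}, and they are recognised by the property that every finite vertex set leaves only finitely many components.
For countable $G$ the subgraph can be taken to be a locally finite tree, so undominating stars are the only obstruction to running a closed curve through~$U$ with the help of ends.
Our starting point is the next question: once compactness is granted, what obstructs a closed curve that uses every edge exactly once?

For locally finite graphs with their ends, Diestel and Kühn~\cite{DK} showed that odd cuts are the only obstruction.
This was one of the first results in the programme of extending finite theorems to compactified graphs, see~\cite{DSurvey}.
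But the ends form a totally disconnected boundary, and many natural boundaries do not.
The Gromov boundary of a hyperbolic graph, for instance, can have any finite dimension.
The most general setting for the question is given by the Hahn--Mazurkiewicz theorem: a metric space is a continuous image of the circle $S^1$ if and only if it is a \emph{Peano continuum}, that is, non-empty, compact, connected and locally connected.

Let $X$ be a Peano continuum.
An \emph{edge} of $X$ is an open set $e\subseteq X$ for which there is a continuous map $\varphi_e\colon[0,1]\to X$ that restricts to a homeomorphism from $(0,1)$ onto~$e$.
Its \emph{endpoints} are $\varphi_e(0)$ and $\varphi_e(1)$, and they may coincide.
An \emph{edge set} of $X$ is a set $E$ of pairwise disjoint edges.
All their endpoints lie in the \emph{ground space} $X\setminus\bigcup E$.
If the ground space is the union of two disjoint closed sets, then the edges in $E$ with one endpoint in each of them form a \emph{cut}.
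A cut is \emph{odd} if it is finite and of odd size.
An \emph{Euler tour} of $X$ is a continuous surjection $S^1\to X$ under which every point of $\bigcup E$ has exactly one preimage.
Every Peano continuum has a \emph{natural} edge set, formed by its maximal open subsets homeomorphic to $(0,1)$, see~\cite{GP}; for a circle one takes the complement of a single point.

The \emph{Eulerianity conjecture} of Gartside and Pitz~\cite{GP} asserts that a Peano continuum with its natural edge set has an Euler tour unless it has an odd cut.
It grew out of a problem of Treybig and Ward~\cite{TW} and the work of Bula, Nikiel and Tymchatyn~\cite{BNT}, whose results cover zero-dimensional ground spaces; see also~\cite{EGP}.
The strongest previous results that we know of are those of Gartside and Pitz themselves.
They proved the conjecture when the ground space consists of finitely many Peano continua, when it is the product of a zero-dimensional space and a Peano continuum, and when it has dimension at most one.
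Our main result proves the conjecture in full, and for arbitrary edge sets:

\begin{customthm}{\ref{thm:main}}
Let $X$ be any Peano continuum with any edge set~$E$.
Then the following two statements are complementary:
\begin{enumerate}
\item $X$ has an odd cut;
\item $X$ has an Euler tour.
\end{enumerate}
\end{customthm}

In particular, a connected locally finite graph without odd cuts has an Euler tour in each of its locally connected metrisable compactifications.
Together with a theorem from~\cite{GP}, Theorem~\ref{thm:main} also characterises the strongly irreducible images of the circle and of the interval, which is what Treybig and Ward asked for.

The combinatorial core of the proof is our second main result, a theorem about finite multigraphs whose vertices are points of a compact space:

\begin{customthm}{\ref{thm:finite}}
For every compact metric space $X$ and every $\eps>0$ there is an $\eta>0$ with the following property.
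Let $H$ be any finite connected multigraph with $V(H)\subseteq X$ all whose degrees are even.
If $H$ is the union of $k$ connected $\eta$-small subgraphs, then $H$ has an Euler tour that is a concatenation of at most $6k$ trails which are $\eps$-small.
\end{customthm}

\noindent Here, a subset of $X$ is \emph{$\eps$-small} if its diameter is at most $\eps$, and a subgraph or trail is $\eps$-small if its vertex set is.
The point is that the bound $6k$ does not depend on the size of~$H$.
Being covered by few small connected pieces is the metric counterpart of toughness, and it is the only thing that we ask of $H$ besides Euler's conditions.

Gartside and Pitz construct their tours from large scales to small ones: they split the space into smaller Peano continua while keeping control of the parity of cuts, and then split these again.
We proceed in the opposite direction.
We take a closed curve that is correct on finitely many edges, and we cut and reassemble it first at a small scale and then at larger and larger ones.
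Each step needs only a bounded number of cuts, so it does only bounded damage at the scales treated before.
This makes a compactness argument possible.

The paper has four further sections.
In Section~\ref{sec:peano} we reduce Theorem~\ref{thm:main} to a technical theorem about rearranging curves.
Section~\ref{sec:rearrange} derives the technical theorem from Theorem~\ref{thm:finite}, which we prove in Section~\ref{sec:finite}.
Section~\ref{sec:overview} collects the characterisations that follow.

For graph-theoretic terms we follow~\cite{DBook}; multigraphs may have loops, which count twice towards the degree.
The proofs of Theorems~\ref{thm:main} and~\ref{thm:finite} use only textbook facts about finite graphs and continua.
For the latter see~\cite{Nadler}.

\section{Euler tours of Peano continua}\label{sec:peano}

\noindent The aim of this section is our duality theorem:

\begin{mainresult}\label{thm:main}
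Let $X$ be any Peano continuum with any edge set~$E$.
Then the following two statements are complementary:
\begin{enumerate}
\item $X$ has an odd cut;
\item $X$ has an Euler tour.
\end{enumerate}
\end{mainresult}

We begin by stating the technical theorem, whose proof is postponed to Section~\ref{sec:rearrange}.
After three short lemmas we then deduce Theorem~\ref{thm:main} from it.

We identify $S^1$ with $\mathbb{R}/\mathbb{Z}$.
A \emph{tour} of $X$ is a continuous surjection $\gamma\colon S^1\to X$.
Any $r\ge1$ points of $S^1$ \emph{cut} $\gamma$ into $r$ curves, its \emph{pieces}, each defined on a non-degenerate compact interval.
A curve is $\eps$-small if its image is.
We write $n_\eps(\gamma)$ for the least number of $\eps$-small pieces into which $\gamma$ can be cut.
This number is finite by uniform continuity.

A tour $\gamma'$ is an \emph{$r$-rearrangement} of $\gamma$ if it is obtained by cutting $\gamma$ into at most $r$ pieces and concatenating these in some order to a closed curve, where each piece is used exactly once, forwards or backwards.
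It is a \emph{rearrangement} of $\gamma$ if it is an $r$-rearrangement for some~$r$.
A rearrangement of a rearrangement of $\gamma$ is again a rearrangement of~$\gamma$.

\begin{theorem}\label{thm:technical}
For every Peano continuum $X$ there is a function $N\colon(0,\infty)\to\N$ with the following property.
For every tour $\gamma$ of $X$ and every $\theta>0$ there is a rearrangement $\gamma'$ of $\gamma$ such that $n_\eps(\gamma')\le N(\eps)$ for all $\eps\ge\theta$.
\end{theorem}

Let us first see how a tour $\gamma$ can run through an edge~$e$.
The set $\gamma^{-1}(e)$ is open, and it is not all of $S^1$ because the endpoints of $e$ lie outside~$e$.
So its components are open arcs.
Consider the function $f=\varphi_e^{-1}\circ\gamma\colon\gamma^{-1}(e)\to(0,1)$.
\begin{equation}\label{eq:limits}
\text{\emph{At both ends of each component of $\gamma^{-1}(e)$, the function $f$ tends to $0$ or~$1$.}}
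\end{equation}
Indeed, $\gamma$ maps such an end to a point outside $e$.
Hence $f$ has no accumulation value in $(0,1)$ there, and by the intermediate value theorem it cannot have both $0$ and $1$ as accumulation values.

We say that $\gamma$ is \emph{simple on} $e$ if all but finitely many points of $e$ have exactly one preimage under~$\gamma$.
Rearranging a tour can change the number of preimages only for the images of the finitely many cutting points.
So if $\gamma$ is simple on $e$, then so are all its rearrangements.

\begin{lemma}\label{lem:simple}
If a tour $\gamma$ is simple on an edge $e$, then $\gamma^{-1}(e)$ is a single open arc, the function $\varphi_e^{-1}\circ\gamma$ is weakly monotone on it, and $\gamma$ maps its two ends to $\varphi_e(0)$ and~$\varphi_e(1)$.
\end{lemma}

\begin{proof}
A continuous real function on an interval that is not weakly monotone attains a whole interval of values at least twice.
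Hence $f=\varphi_e^{-1}\circ\gamma$ is weakly monotone on each component of $\gamma^{-1}(e)$.
By~\eqref{eq:limits} it tends to $0$ at one end of the component and to $1$ at the other.
Thus every component is mapped onto $e$, and so there is only one.
\end{proof}

The absence of odd cuts is needed only in the next lemma, which handles finitely many edges.
Passing to a finite multigraph in this way is standard, compare~\cite{EGP,GP}.

\begin{lemma}\label{lem:finiteF}
Let $X$ be a Peano continuum with an edge set $E$, and suppose that $X$ has no odd cut.
Then for every finite set $F\subseteq E$ there is a tour of $X$ that is simple on all the edges in~$F$.
\end{lemma}

\begin{proof}
By the Hahn--Mazurkiewicz theorem we may assume that $F$ is non-empty.
Let $Y=X\setminus\bigcup F$.
Deleting the points $\varphi_e(1/2)$ with $e\in F$ from $X$ leaves an open, and hence locally connected, subspace.
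This retracts onto $Y$ by collapsing each half of an edge in $F$ to its endpoint.
So the compact space $Y$ is locally connected.
It therefore has only finitely many components, and these are Peano continua.

Let $H$ be the multigraph whose vertices are the components of $Y$ and in which every $e\in F$ joins the components containing its endpoints.
It is connected because $X$ is.
Every component $K$ of $Y$ splits the ground space into two closed sets, its part in $K$ and its part in $Y\setminus K$.
The closure of an edge in $E\setminus F$ is a connected subset of $Y$, so the resulting cut consists precisely of the edges of $H$ at $K$ that are not loops.
Hence all degrees of $H$ are even, and $H$ has an Euler tour.

We follow this Euler tour in $X$, running injectively through the edges in $F$ and joining consecutive edges by a curve in the component $K$ between them.
Since Peano continua are path-connected continuous images of $[0,1]$, we can choose each of these curves so that its image is all of~$K$.
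The result is a tour as required.
\end{proof}

Our third lemma is a classical compactness criterion for curves, going back to Fréchet~\cite{Frechet}.
We include its short proof.

\begin{lemma}\label{lem:compact}
Let $\gamma_1,\gamma_2,\ldots$ be tours of $X$ such that $\sup_i n_\eps(\gamma_i)<\infty$ for every $\eps>0$.
Then there are homeomorphisms $h_i\colon S^1\to S^1$ such that a subsequence of the maps $\gamma_i\circ h_i^{-1}$ converges uniformly to a tour of~$X$.
\end{lemma}

\begin{proof}
For $j\ge1$ let $L_j=\sup_i n_{2^{-j}}(\gamma_i)$.
For all $i$ and $j$, divide $S^1$ into at most $L_j$ arcs whose images under $\gamma_i$ are $2^{-j}$-small.
Let $\mu_{ij}$ be the probability measure on $S^1$ that gives these arcs equal mass and is uniform on each of them.
The probability measure $\mu_i=\sum_{j\ge1}2^{-j}\mu_{ij}$ has full support and no atoms.
So $h_i(t)=\mu_i([0,t])$ defines a homeomorphism of~$S^1$.

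Under $h_i$, each arc of the $j$th division becomes an arc of length at least $2^{-j}/L_j$.
Two points at a smaller distance than this lie in the same or in consecutive image arcs.
Their images under $\gamma_i\circ h_i^{-1}$ therefore have distance at most $2\cdot2^{-j}$.
Thus the maps $\gamma_i\circ h_i^{-1}$ are equicontinuous, and the Arzelà--Ascoli theorem provides a uniformly convergent subsequence.
The image of its limit is dense and compact, so the limit is a tour.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show first that (i) and (ii) exclude each other.
Let $\gamma$ be an Euler tour, and let $F$ be a finite cut, given by closed sets $A$ and $B$ that partition the ground space.
By Lemma~\ref{lem:simple}, the sets $I_e=\gamma^{-1}(e)$ with $e\in E$ are disjoint open arcs whose ends are mapped to the endpoints of~$e$.
Let $A'$ be the union of $\gamma^{-1}(A)$ with all the arcs $I_e$ that have both ends in $\gamma^{-1}(A)$, and define $B'$ likewise.
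These two sets are disjoint.
They are also closed, since only finitely many arcs $I_e$ exceed any given positive length.
Their union is what remains of $S^1$ when the arcs $I_e$ with $e\in F$ are deleted.
The components of this remainder lie alternately in $A'$ and in $B'$ as we go round the circle, so $|F|$ is even.

Now suppose that $X$ has no odd cut; we construct an Euler tour.
As $X$ is separable, $E$ is countable.
So $E$ is the union of finite sets $F_1\subseteq F_2\subseteq\cdots$.
For every $i$ we take the tour that Lemma~\ref{lem:finiteF} provides for $F_i$, and we rearrange it by Theorem~\ref{thm:technical} with $\theta=1/i$.
This gives a tour $\gamma_i$ that is simple on all the edges in $F_i$ and satisfies $n_\eps(\gamma_i)\le N(\eps)$ for all $\eps\ge1/i$.
For fixed $\eps$, this bound holds for all but finitely many $i$, so $\sup_i n_\eps(\gamma_i)$ is finite.
By Lemma~\ref{lem:compact} we may assume, after reparametrising and passing to a subsequence, that the $\gamma_i$ converge uniformly to a tour~$\gamma$.

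We claim that $\gamma^{-1}(x)$ is connected for every point $x$ of an edge $e\in E$.
Let $s$ and $t$ be distinct points of $\gamma^{-1}(x)$.
For all large $i$, the tour $\gamma_i$ is simple on $e$, and $\gamma_i(s)$ and $\gamma_i(t)$ lie in the open set~$e$.
By Lemma~\ref{lem:simple}, one of the two arcs of $S^1$ between $s$ and $t$ is then mapped by $\gamma_i$ into the segment of $e$ between $\gamma_i(s)$ and $\gamma_i(t)$.
For infinitely many $i$ this is the same arc.
Since $\gamma_i(s)$ and $\gamma_i(t)$ both tend to $x$, the limit $\gamma$ maps this arc to~$x$.
This proves the claim.

If $E$ is empty, then $\gamma$ is an Euler tour already.
Otherwise $\gamma$ is not constant, and we remove its pauses by collapsing every maximal arc on which it is constant to a point.
The quotient of $S^1$ is again a circle, and $\gamma$ induces a tour on it; this is the monotone--light factorisation of $\gamma$, see~\cite{Nadler}.
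By our claim, every point of $\bigcup E$ has exactly one preimage under the induced tour.
\end{proof}

\section{Rearranging tours}\label{sec:rearrange}

\noindent In this section we derive the technical theorem, Theorem~\ref{thm:technical}, from Theorem~\ref{thm:finite}.

Theorem~\ref{thm:finite} will allow us to bound $n_\eps$ for any single~$\eps$.
The obvious plan would be to do so for smaller and smaller $\eps$ in turn.
But the number of cuts needed at a small scale depends on the tour, and these cuts can undo everything that has been achieved at larger scales.
So we treat the small scales first.
The following lemma shows that a bound at a sufficiently small scale limits the number of cuts needed at the next larger one.

\begin{lemma}\label{lem:onescale}
For every Peano continuum $X$ and every $\eps>0$ there are $\delta(\eps)>0$ and $K(\eps)\in\N$ with the following property.
Every tour $\gamma$ of $X$ with $n_{\delta(\eps)}(\gamma)\le m$ has an $m^2$-rearrangement $\gamma'$ with $n_\eps(\gamma')\le K(\eps)$.
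\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:technical}]
If $\gamma'$ is an $r$-rearrangement of a tour $\gamma$, then
\begin{equation}\label{eq:damage}
n_\eps(\gamma')\le n_\eps(\gamma)+r\qquad\text{for every }\eps>0.
\end{equation}
To see this, cut $\gamma$ both at the points witnessing $n_\eps(\gamma)$ and at the points used for the rearrangement.
The resulting pieces are $\eps$-small, and $\gamma'$ is a concatenation of them.

With $\delta$ and $K$ as in Lemma~\ref{lem:onescale}, put $\eps_1=1$ and $\eps_{j+1}=\min\{\delta(\eps_j),\eps_j/2\}$, and write $K_j=K(\eps_j)$.
For $\eps>0$ we define
\[
N(\eps)=K_j+\sum_{i=2}^{j}K_i^2,\qquad\text{where $j$ is least with }\eps_j\le\eps.
\]

Now let $\gamma$ and $\theta$ be given, and choose $J$ with $\eps_J\le\theta$.
We construct rearrangements $\gamma^J,\gamma^{J-1},\ldots,\gamma^1$ of $\gamma$, in this order, such that $n_{\eps_j}(\gamma^j)\le K_j$ for all~$j$.
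To obtain $\gamma^J$ we apply Lemma~\ref{lem:onescale} to $\gamma$ and $\eps_J$, with $m$ as large as necessary.
Suppose that $\gamma^{j+1}$ has been constructed.
Then $n_{\delta(\eps_j)}(\gamma^{j+1})\le n_{\eps_{j+1}}(\gamma^{j+1})\le K_{j+1}$.
So Lemma~\ref{lem:onescale} yields $\gamma^j$ as a $K_{j+1}^2$-rearrangement of~$\gamma^{j+1}$.

We claim that $\gamma'=\gamma^1$ is as required.
Given $\eps\ge\theta$, let $j$ be least with $\eps_j\le\eps$, and note that $j\le J$.
Applying~\eqref{eq:damage} to each of the steps from $\gamma^j$ to $\gamma^1$, we get
\[
n_\eps(\gamma^1)\le n_{\eps_j}(\gamma^1)\le n_{\eps_j}(\gamma^j)+\sum_{i=2}^{j}K_i^2\le N(\eps).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:onescale}]
Let $\eta$ be provided by Theorem~\ref{thm:finite} for $X$ and $\eps/2$, and put $\delta=\min\{\eta/3,\eps/4\}$.
Since $X$ is compact and locally connected, it is the union of finitely many non-empty connected $\delta$-small sets $C_1,\ldots,C_k$.
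We show that the lemma holds with $\delta(\eps)=\delta$ and $K(\eps)=6k$.

Let $\gamma$ be a tour.
We may assume that $m=n_\delta(\gamma)$, and we cut $\gamma$ into $\delta$-small pieces $P_1,\ldots,P_m$.
For every two pieces whose images meet, we choose one common point of their images and cut both pieces once more, each at a time at which it visits this point (unless it has been cut at that time already).
In this way every $P_i$ is cut into at most $m$ subpieces.

Let $H$ be the multigraph whose edges are these at most $m^2$ subpieces and whose vertices are the points of $X$ at which they start or end.
The tour $\gamma$ defines an Euler tour of $H$, so $H$ is connected and its degrees are even.
Conversely, every Euler tour of $H$ defines an $m^2$-rearrangement of~$\gamma$.
Each $P_i$ corresponds to a trail in $H$, and by construction two of these trails share a vertex whenever the images of the two pieces meet.

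For $\ell\le k$, let $H_\ell$ be the union of the trails of all the pieces $P_i$ whose images meet~$C_\ell$.
The subgraphs $H_\ell$ are $3\delta$-small, and their union is~$H$.
Moreover, each $H_\ell$ is connected.
Indeed, the images of its pieces are finitely many closed sets that all meet $C_\ell$, and they cover $C_\ell$ because $\gamma$ is surjective.
If $H_\ell$ were disconnected, they would fall into two non-empty classes with disjoint unions, contradicting that $C_\ell$ is connected.

By Theorem~\ref{thm:finite}, some Euler tour of $H$ is a concatenation of at most $6k$ trails that are $\eps/2$-small.
Every point on the curve defined by such a trail lies within distance $\delta$ of one of its vertices.
So this curve has diameter at most $\eps/2+2\delta\le\eps$.
Hence the Euler tour defines an $m^2$-rearrangement $\gamma'$ of $\gamma$ with $n_\eps(\gamma')\le6k$.
\end{proof}

\section{Euler tours of finite graphs}\label{sec:finite}

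\noindent It remains to prove our second main result:

\begin{mainresult}\label{thm:finite}
For every compact metric space $X$ and every $\eps>0$ there is an $\eta>0$ with the following property.
Let $H$ be any finite connected multigraph with $V(H)\subseteq X$ all whose degrees are even.
If $H$ is the union of $k$ connected $\eta$-small subgraphs, then $H$ has an Euler tour that is a concatenation of at most $6k$ trails which are $\eps$-small.
\end{mainresult}

For the rest of this section we fix the space $X$, and $H$ always denotes a finite multigraph with $V(H)\subseteq X$.
It is convenient to work with sets of edges rather than subgraphs.
For $F\subseteq E(H)$ we write $V(F)$ for the set of vertices incident with an edge in~$F$.
We call $F$ \emph{connected} if it is non-empty and the multigraph $(V(F),F)$ is connected, and \emph{$\eps$-small} if $V(F)$ is.
We write $\odd(F)$ for the number of vertices of odd degree in $(V(F),F)$.
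For disjoint sets $F$ and $F'$ we have
\begin{equation}\label{eq:odd}
\odd(F)+\odd(F')=\odd(F\cup F')+2z,
\end{equation}
where $z$ is the number of vertices that have odd degree both in $F$ and in~$F'$.

We would like to partition $E(H)$ into few small connected sets with few vertices of odd degree.
The following two lemmas deal with the two occurrences of `few' separately.
In both, $\eta$ depends on $X$ and $\eps$ only.

\begin{lemma}\label{lem:group}
For every $\eps>0$ there is an $\eta>0$ such that the following holds for all $H$ and~$k$.
If $E(H)$ is the union of at most $k$ connected $\eta$-small sets, then every partition of $E(H)$ into connected $\eta$-small sets can be coarsened to a partition into at most $k$ connected $\eps$-small sets.
\end{lemma}

\begin{lemma}\label{lem:parity}
For every $\eps>0$ there is an $\eta>0$ such that the following holds for all $H$ and~$k$.
If all degrees of $H$ are even and $E(H)$ has a partition into at most $k$ connected $\eta$-small sets, then $E(H)$ has a partition $\cD$ into connected $\eps$-small sets with $\sum_{D\in\cD}\odd(D)\le2k$.
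\end{lemma}

\noindent Lemma~\ref{lem:group} can be viewed as a finite analogue of Bing's partitioning theorem for Peano continua~\cite{Bing}.
Note that Lemma~\ref{lem:parity} does not bound the number of sets in~$\cD$.

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Choose $\eta_1\ge\eta_2\ge\eta>0$ as follows: $\eta_1$ by Lemma~\ref{lem:group} for $\eps$, then $\eta_2$ by Lemma~\ref{lem:parity} for $\eta_1$, and then $\eta$ by Lemma~\ref{lem:group} for~$\eta_2$.

Let $H$ be as in the theorem; we may assume that it has an edge.
Then $E(H)$ is the union of at most $k$ connected $\eta$-small sets.
In particular, every single edge forms a connected $\eta$-small set.
Lemma~\ref{lem:group}, applied to the partition into single edges, partitions $E(H)$ into at most $k$ connected $\eta_2$-small sets.
So Lemma~\ref{lem:parity} gives a partition $\cD$ of $E(H)$ into connected $\eta_1$-small sets with $\sum_{D\in\cD}\odd(D)\le2k$.
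By Lemma~\ref{lem:group} again, $\cD$ can be coarsened to a partition into connected $\eps$-small sets $F_1,\ldots,F_\ell$ with $\ell\le k$.
By~\eqref{eq:odd} we still have $\sum_i\odd(F_i)\le2k$.

The edge set of a connected multigraph with $2t$ vertices of odd degree can be partitioned into $\max\{1,t\}$ trails.
Applying this to every $F_i$, we partition $E(H)$ into at most $\ell+k\le2k$ trails, all $\eps$-small.
Since the degrees of $H$ are even, every vertex occurs an even number of times as an end of these trails.
We can therefore concatenate them to at most $2k$ closed trails.

As long as there is more than one closed trail, two of them share a vertex, because $H$ is connected.
We splice these two together at that vertex, which splits at most two of the $\eps$-small trails into two.
After fewer than $2k$ such steps we arrive at an Euler tour of $H$, and it is a concatenation of at most $2k+2\cdot2k=6k$ trails that are $\eps$-small.
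\end{proof}

The proofs of the two lemmas follow a common plan.
Given $\eps$, we fix a cover of $X$ by $\eps/2$-small sets $B_1,\ldots,B_M$, and we split off the parts of $H$ near these sets one at a time.
What we split off is small and needs no further attention.
What remains must again consist of few small connected sets, and we allow their diameters to triple in each round.
We can afford this because $M$ is fixed before $\eta$ is chosen.

\begin{proof}[Proof of Lemma~\ref{lem:group}]
Let $B_1,\ldots,B_M$ be as above, and put $\eta=\eps/(6\cdot4^M)$.
Let $\cD$ be the given partition of $E(H)$.
Let $\Gamma$ be the graph on $\cD$ in which distinct $D$ and $D'$ are adjacent if $V(D)$ meets $V(D')$.
We call a set $S\subseteq\cD$ \emph{connected} if it is non-empty and $\Gamma[S]$ is connected; in this case $\bigcup S$ is a connected set of edges.
We write $V(S)$ for $V(\bigcup S)$, and call $S$ \emph{$\rho$-small} if $V(S)$ is.
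By induction on $m=0,\ldots,M$ we prove the following for all $\rho>0$ and all~$\ell$.

\begin{quote}
\emph{If $S_1,\ldots,S_\ell\subseteq\cD$ are connected and $\rho$-small, and every $V(S_i)$ meets $B_1\cup\dots\cup B_m$, then $S=S_1\cup\dots\cup S_\ell$ can be partitioned into at most $\ell$ connected $(\eps/2+4^m\rho)$-small sets.}
\end{quote}

For $m=0$ we have $\ell=0$, and there is nothing to show.
So let $m\ge1$.
Call $S_i$ \emph{near} if $V(S_i)$ meets $B_m$, and let $A$ be the union of the near sets.
Call $S_i$ \emph{far} if it is disjoint from $A$, and let $R$ be the union of the far sets.
No set is both near and far, but some may be neither.
Let $W$ be the union of the vertex sets of those components of $\Gamma[S\setminus R]$ that meet~$A$.
Then $A\subseteq W$.

Each of these components includes a near set, because near sets are connected and avoid~$R$.
So there are no more of them than there are near sets.
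Every element of $W$ lies in some $S_i$ that is not far.
This $S_i$ intersects a near set, so all of $V(S_i)$ lies within distance $2\rho$ of~$B_m$.
Hence $W$ is $(\eps/2+4\rho)$-small, and we can use the components of $\Gamma[W]$ as classes of our partition.

Next, we enlarge the far sets so that their union becomes $S\setminus W$.
Consider any $D\in S\setminus(W\cup R)$, choose a set $S_i$ containing it, and let $C$ be the vertex set of the component of $\Gamma[S_i\setminus R]$ that contains~$D$.
As $C$ is connected in $\Gamma[S\setminus R]$ and $D\notin W$, the set $C$ avoids~$W$.
But $S_i$ is not far, so it meets $A\subseteq W$, and thus $C\neq S_i$.
Since $S_i$ is connected, $C$ has a neighbour in $S_i\setminus C$, and this neighbour must lie in~$R$.
We add $C$ to one of the original far sets containing that neighbour.

When this has been done for all $D$, the enlarged far sets are connected and their union is $S\setminus W$.
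They are $3\rho$-small, since every set $C$ added to a far set $S_j$ is $\rho$-small and $V(C)$ meets $V(S_j)$.
And for every far set $S_j$ the set $V(S_j)$ meets $B_1\cup\dots\cup B_{m-1}$, because $S_j$ is not near.
By the induction hypothesis, $S\setminus W$ can be partitioned into connected $(\eps/2+4^{m-1}\cdot3\rho)$-small sets, no more than there are far sets.
Together with the components of $\Gamma[W]$ they form the required partition of $S$, which completes the induction.

Finally, let $E(H)$ be the union of the connected $\eta$-small sets $Q_1,\ldots,Q_\ell$, where $\ell\le k$.
The sets $S_i=\{\,D\in\cD\mid D\cap Q_i\neq\emptyset\,\}$ are connected and $3\eta$-small, and their union is~$\cD$.
The lemma now follows from the case $m=M$ and $\rho=3\eta$, as $\eps/2+4^M\cdot3\eta=\eps$.
\end{proof}

For the second lemma we recall the standard fact behind $T$-joins.
If $Q$ is a connected set of edges and $T\subseteq V(Q)$ has even size, then there is a set $J\subseteq Q$ without cycles in which precisely the vertices in $T$ have odd degree.
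Indeed, pair up the vertices in $T$, and take the symmetric difference of the paths that join the pairs in a spanning tree.

\begin{proof}[Proof of Lemma~\ref{lem:parity}]
Let $B_1,\ldots,B_M$ be as above, and put $\eta=\eps/(2\cdot3^M)$.
By induction on $m=0,\ldots,M$ we prove the following for all $\rho>0$ and all~$\ell$.

\begin{quote}
\emph{If $Q_1,\ldots,Q_\ell\subseteq E(H)$ are disjoint, connected and $\rho$-small, and every $V(Q_i)$ meets $B_1\cup\dots\cup B_m$, then $F=Q_1\cup\dots\cup Q_\ell$ has a partition $\cD$ into $(\eps/2+3^m\rho)$-small sets with $\sum_{D\in\cD}\odd(D)\le\odd(F)+2\ell$.}
\end{quote}

Again the case $m=0$ is trivial, so let $m\ge1$.
We may assume that $V(Q_i)$ meets $B_m$ precisely for $i\le a$, where $0\le a\le\ell$.
Put
\[
A=Q_1\cup\dots\cup Q_a\qquad\text{and}\qquad R=Q_{a+1}\cup\dots\cup Q_\ell.
\]
Let $T$ be the set of vertices in $V(A)$ that have odd degree in~$R$.
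Write $T$ as a disjoint union of sets $T_i\subseteq V(Q_i)$ with $i\le a$.
From every $T_i$ of odd size we remove one vertex, and we let $Z$ be the set of removed vertices.
Then $|Z|\le a$.
For every $i\le a$ choose a set $J_i\subseteq Q_i$ without cycles in which precisely the remaining vertices of $T_i$ have odd degree.
We split $F$ into
\[
F'=R\cup J_1\cup\dots\cup J_a\qquad\text{and}\qquad D_0=F\setminus F'.
\]
As $D_0\subseteq A$, the set $D_0$ is $(\eps/2+2\rho)$-small.

The sets $J_i$ are disjoint, and so are the sets~$T_i$.
Hence the vertices of odd degree in $J_1\cup\dots\cup J_a$ are those in $T\setminus Z$.
It follows that a vertex in $V(A)$ has odd degree in $F'$ only if it lies in~$Z$.
Vertices outside $V(A)$ are not incident with $D_0$ at all.
Thus~\eqref{eq:odd} gives
\begin{equation}\label{eq:step}
\odd(D_0)+\odd(F')\le\odd(F)+2a.
\end{equation}

Every component of a forest $(V(J_i),J_i)$ has a leaf.
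This leaf lies in $T$, and therefore in $V(Q_j)$ for some $j>a$.
We add the edges of the component to one such~$Q_j$.
When this has been done for all components of all $J_i$, the enlarged sets $Q_{a+1},\ldots,Q_\ell$ partition~$F'$.
They are connected and $3\rho$-small, and each has a vertex in $B_1\cup\dots\cup B_{m-1}$.
By the induction hypothesis, $F'$ has a partition $\cD'$ into $(\eps/2+3^m\rho)$-small sets with
\[
\sum_{D\in\cD'}\odd(D)\le\odd(F')+2(\ell-a).
\]
We obtain $\cD$ from $\cD'$ by adding $D_0$ if it is non-empty.
By~\eqref{eq:step}, this completes the induction.

The case $m=M$ and $\rho=\eta$, together with $\odd(E(H))=0$, yields a partition $\cD$ of $E(H)$ into $\eps$-small sets with $\sum_{D\in\cD}\odd(D)\le2k$.
Replacing each of its sets with the edge sets of its components does not change this sum.
\end{proof}

This completes the proof of Theorem~\ref{thm:finite}, and with it the proofs of Theorem~\ref{thm:technical} and Theorem~\ref{thm:main}.

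\section{Overview of the resulting characterisations}\label{sec:overview}

\noindent We close by spelling out what Theorem~\ref{thm:main} says about compactified graphs and about irreducible curves.

Let $G$ be a connected locally finite graph, viewed as a 1-complex, and let $X$ be a metrisable compactification of~$G$.
If $X$ is not locally connected, then it has no tour at all.
Otherwise $X$ is a Peano continuum.
The locally compact space $G$ is open in $X$, so the interiors of the edges of $G$ form an edge set of $X$, and we consider Euler tours with respect to this edge set.

\begin{corollary}[Compactified graphs]\label{cor:graphs}
Let $G$ be any connected locally finite graph and let $X$ be any locally connected metrisable compactification of~$G$.
Then the following two statements are complementary:
\begin{enumerate}
\item $G$ has a finite cut of odd size whose two sides have disjoint closures in~$X$;
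\item $X$ has an Euler tour.
\end{enumerate}
\end{corollary}

\begin{proof}
The ground space is $V(G)\cup(X\setminus G)$, and we claim that $V(G)$ is dense in it.
Otherwise some point of $X\setminus G$ has a connected open neighbourhood $O$ that contains no vertex.
Then $O$ meets the interior $e$ of some edge, and $O\cap e$ is a non-empty proper subset of $O$ that is both open and closed in $O$, a contradiction.
Hence the cuts of $X$ are precisely the cuts of $G$ whose sides have disjoint closures, and Theorem~\ref{thm:main} applies.
\end{proof}

Suppose, for example, that the edges of $G$ are given positive lengths and that the completion $X$ of the resulting metric space is compact.
Then $X$ is a length space, and hence locally connected.
The two sides of any finite cut have positive distance.
So $X$ has an Euler tour if and only if $G$ has no finite cut of odd size.
The compactifications that arise in this way include the end compactification, the Floyd compactifications and, for hyperbolic $G$, the Gromov compactification; see~\cite{Geo}.
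For these spaces, the three cases of the conjecture quoted in the introduction apply only when the boundary has dimension at most one.

A continuous surjection is \emph{strongly irreducible} if it maps no proper closed subset of its domain onto its range.
Harrold~\cite{Harrold} proved that every non-degenerate Peano continuum without edges is a strongly irreducible image of $[0,1]$, and Treybig and Ward~\cite{TW} asked for a characterisation of all such images.
The link to Euler tours is the following theorem.

\begin{theorem}[Gartside and Pitz~\cite{GP}]\label{thm:GP}
A Peano continuum with more than one point is a strongly irreducible image of $S^1$ if and only if it has an Euler tour with respect to its natural edge set.
\end{theorem}

For points $x$ and $y$ of a Peano continuum $X$, possibly equal, we write $X+xy$ for the Peano continuum obtained from $X$ by attaching a new edge with endpoints $x$ and~$y$.
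In the next corollary, all cuts refer to natural edge sets.

\begin{corollary}[Irreducible curves]\label{cor:TW}
Let $X$ be any metric space with more than one point.
\begin{enumerate}
\item $X$ is a strongly irreducible image of $S^1$ if and only if $X$ is a Peano continuum without odd cuts.
\item $X$ is a strongly irreducible image of $[0,1]$ if and only if $X$ is a Peano continuum and there are $x,y\in X$ such that $X+xy$ has no odd cut.
\end{enumerate}
\end{corollary}

\begin{proof}
By the Hahn--Mazurkiewicz theorem we may assume that $X$ is a Peano continuum.
Then (i) follows from Theorem~\ref{thm:main} and Theorem~\ref{thm:GP}.
For (ii) it therefore suffices to show that $X$ is a strongly irreducible image of $[0,1]$ if and only if some $X+xy$ is a strongly irreducible image of~$S^1$.

Suppose that a strongly irreducible map $[0,1]\to X$ starts in $x$ and ends in~$y$.
We close it up to a tour of $X+xy$ by running injectively through the new edge~$e$.
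Any closed set that this tour maps onto $X+xy$ includes the preimage of~$e$.
It also includes $[0,1]$, since its intersection with $[0,1]$ is mapped onto~$X$.
So the tour is strongly irreducible.

Conversely, let $\gamma$ be a strongly irreducible tour of $X+xy$, and let $e$ be the new edge.
If $\gamma^{-1}(e)$ has more than one component, then two of the ends of these components have the same limit in~\eqref{eq:limits}.
Next to these two ends we find disjoint open arcs $I_1,I_2\subseteq\gamma^{-1}(e)$ with $\gamma(I_2)\subseteq\gamma(I_1)$.
Then $\gamma$ maps $S^1\setminus I_2$ onto $X+xy$, a contradiction.
Hence $\gamma^{-1}(e)$ is a single open arc $I$, and $\gamma$ maps the closed arc $S^1\setminus I$ onto~$X$.
If it mapped a proper closed subset $A$ of this arc onto $X$, then it would map the proper closed subset $A\cup\overline{I}$ of $S^1$ onto $X+xy$.
So the restriction of $\gamma$ to $S^1\setminus I$ is strongly irreducible.
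\end{proof}

\begin{thebibliography}{99}

\bibitem{Bing}
R.~H. Bing, \emph{Partitioning a set}, Bull. Amer. Math. Soc. \textbf{55} (1949), 1101--1110.

\bibitem{BNT}
W.~Bula, J.~Nikiel and E.~D. Tymchatyn, \emph{The Königsberg bridge problem for Peano continua}, Canad. J. Math. \textbf{46} (1994), 1175--1187.

\bibitem{BK}
C.~Bürger and J.~Kurkofka, \emph{Duality theorems for stars and combs IV: Undominating stars}, arXiv:2004.00591 (2020).

\bibitem{DBook}
R.~Diestel, \emph{Graph Theory}, 5th ed., Graduate Texts in Mathematics 173, Springer, 2016.

\bibitem{DSurvey}
R.~Diestel, \emph{Locally finite graphs with ends: a topological approach}, arXiv:0912.4213 (2009).

\bibitem{DK}
R.~Diestel and D.~Kühn, \emph{On infinite cycles I}, Combinatorica \textbf{24} (2004), 69--89.

\bibitem{EGP}
B.~Espinoza, P.~Gartside and M.~Pitz, \emph{Graph-like compacta: characterizations and Eulerian loops}, J. Graph Theory \textbf{95} (2020), 209--239.

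\bibitem{Frechet}
M.~Fréchet, \emph{Sur quelques points du calcul fonctionnel}, Rend. Circ. Mat. Palermo \textbf{22} (1906), 1--74.

\bibitem{GP}
P.~Gartside and M.~Pitz, \emph{Eulerian spaces}, Mem. Amer. Math. Soc. \textbf{292} (2023).

\bibitem{Geo}
A.~Georgakopoulos, \emph{Graph topologies induced by edge lengths}, Discrete Math. \textbf{311} (2011), 1523--1542.

\bibitem{Harrold}
O.~G. Harrold, \emph{A note on strongly irreducible maps of an interval}, Duke Math. J. \textbf{6} (1940), 750--752.

\bibitem{Nadler}
S.~B. Nadler, \emph{Continuum Theory: An Introduction}, Marcel Dekker, 1992.

\bibitem{TW}
L.~B. Treybig and L.~E. Ward, \emph{The Hahn--Mazurkiewicz problem}, in: Topology and Order Structures I, Math. Centre Tracts 142, Amsterdam, 1981, 95--105.

\end{thebibliography}

\end{document}
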